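# Groups of type F∞ with solvable word problem and no finite complete rewriting system

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the Anick–Groves–Squier theorem, a group with a finite complete rewriting system has solvable word problem and is of type $F_\infty$. We show that the converse is false. The counterexamples include a three-generator wreath product with polynomial-time word problem and a regular normal form, the pure braided Thompson group, and an infinite simple group. The proof bounds the size of any complete rewriting system from below by the exponential growth rate of the Betti numbers. In our examples this bound is infinite.

## 1. Introduction

A *finite complete rewriting system* (FCRS) for a group $G$ is a finite monoid presentation of $G$ whose relations, read as rules $\ell\to r$, are terminating and confluent. Any finite generating set is allowed. An FCRS solves the word problem. By theorems of Squier, Anick, Groves and Brown [Sq, An, Gr, Br2], it also forces $G$ to be of type $F_\infty$: there is a $K(G,1)$ with finitely many cells in each dimension.

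Squier's work began a search for finiteness conditions that characterise the existence of an FCRS; see the survey [GM]. For groups, the basic question is whether the two conditions above suffice.

> Does every group of type $F_\infty$ with solvable word problem have an FCRS?

**Previous results.** Three obstructions were known for groups.

1. The word problem may be unsolvable, even when there is a finite $K(G,1)$ [CM].
2. Type $F_\infty$ may fail. The Stallings–Bieri groups [Bi] give, for each finite $n$, a group of type $F_n$ with solvable word problem and no FCRS. Skipper, Witzel and Zaremsky [SWZ] give simple groups with these properties.
3. There may be no *rational cross-section*, that is, no regular language of unique representatives. Bodart [Bo] gave the first finitely presented example with solvable word problem. Infinite torsion groups also have none, and a finitely presented one was recently announced [OA]. I know of no proof that either of these groups is of type $F_\infty$.

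For monoids that are not groups, further obstructions are known, and homological finiteness is known to be insufficient [SOK, Ko, KK]. Squier's homotopical condition, finite derivation type, adds nothing for finitely presented groups, where it is equivalent to $FP_3$ [CO]. To my knowledge the question for groups has remained open.

**New results.** Let $F$ be Thompson's group. Put

$$D=\mathbb Z[\tfrac12]\cap(0,1),\qquad X=\{(d,e)\in D^2:d<e\},\qquad W=\mathbb Z[X]\rtimes F,$$

where $\mathbb Z[X]$ is the free abelian group on $X$. Write $(2n-1)!!=1\cdot3\cdots(2n-1)\ge n!$.

**Theorem 1.** *Each of the following groups is of type $F_\infty$, has solvable word problem, and has no FCRS.*

*(a) The group $W$. It is torsion-free and three-generated, has polynomial-time word problem, and has a rational cross-section. It satisfies $\dim H_n(W;\mathbb Q)\ge(2n-1)!!$.*

*(b) The pure braided Thompson group $BF$. It satisfies $\dim H_{3n}(BF;\mathbb Q)\ge(2n-1)!!$.*

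*(c) An infinite simple group, constructed in Section 5.*

In particular, $W$ escapes all three known obstructions.

**Corollary 2.** *Let $G_0$ be $W$ or $BF$.*

*(i) If a finite-index subgroup of $G$ retracts onto a finite-index subgroup of $G_0$, then $G$ has no FCRS. This applies to $G_0*H$ and $G_0\times H$ for every group $H$, and to every group commensurable with $G_0$.*

*(ii) The equational theory of $G_0$-sets has no finite complete term rewriting system over any finite one-sorted signature.*

So these groups do not even have an FCRS *stably*, in the sense of Gray and Linton [GL].

**Method.** The starting point is the idea of Ikebuchi [Ik], building on Malbos and Mimram [MM], of using homology as a *numerical* lower bound on the size of a rewriting system. There, low-degree homology bounds the number of rules. Here we apply the idea to complete systems in every degree and let the degree tend to infinity. The resulting inequality follows easily from Brown's theorem. The main point is that groups of type $F_\infty$ can violate it.

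The method says nothing about groups with a finite $K(G,1)$. It does not settle whether all hyperbolic or automatic groups have an FCRS.

## 2. A lower bound on the size of a complete system

We use the following form of the Anick–Groves–Squier theorem.

**Theorem (Brown [Br2]).** *Let $(A,R)$ be a complete rewriting system for $G$ in which every letter is irreducible. There is a $K(G,1)$ with one vertex whose $n$-cells correspond to the tuples $(w_1,\dots,w_n)$ of nonempty irreducible words such that:*

- *$w_1\in A$;*
- *for $i<n$, the word $w_iw_{i+1}$ is reducible, but all its proper prefixes are irreducible.*

**Proposition 3.** *Let $(A,R)$ be an FCRS for $G$, and let $s$ be the sum of the lengths of the left-hand sides. For every field $k$, every finite-dimensional $kG$-module $E$ and every $n\ge1$,*

$$\dim_k H_n(G;E)\le |A|\,s^{\,n-1}\dim_kE .$$

*In particular, $s\ge\limsup_n(\dim_kH_n(G;k))^{1/n}$.*

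*Proof.* Replace each right-hand side by its normal form. Then delete the reducible letters and the rules whose left-hand sides contain them. The new system terminates and has the same irreducible words, so it is an FCRS for $G$. Neither $|A|$ nor $s$ has increased. We may therefore apply Brown's theorem.

Let $(w_1,\dots,w_n)$ be a cell. Since $w_iw_{i+1}$ is reducible and its proper prefixes are not, some left-hand side $\ell$ is a suffix of it. Since $w_{i+1}$ is irreducible, $w_{i+1}$ is a proper suffix of $\ell$. So there are at most $s$ choices for each of $w_2,\dots,w_n$, and at most $|A|s^{n-1}$ cells of dimension $n$. Cellular homology with coefficients in $E$ gives the bound. ∎

To bound homology from below, we pair cocycles with tori. If $g_1,\dots,g_m$ commute pairwise, then

$$[g_1,\dots,g_m]=\sum_{\tau\in S_m}\operatorname{sgn}(\tau)\,[g_{\tau(1)}|\cdots|g_{\tau(m)}]$$

is a cycle in the bar complex with trivial coefficients. It represents the image of the fundamental class of $\mathbb Z^m$.

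## 3. The group $W$

Recall that $F$ is the group of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with slopes in $2^{\mathbb Z}$. It is two-generated and torsion-free. It acts transitively on increasing $k$-tuples in $D$, with stabilisers isomorphic to $F^{k+1}$ [CFP]. It is of type $F_\infty$ [BG]. Consequently:

**(★)** $F$ acts faithfully and transitively on $X$, with finitely many orbits on each $X^k$. The pointwise stabiliser of a finite subset of $X$ is a finite power of $F$, and so is of type $F_\infty$.

Multiplication in $W$ is $(v,f)(v',f')=(v+fv',ff')$. We also regard $v\in\mathbb Z[X]$ as a finitely supported function on $X$. Let $\xi=(\frac12,\frac34)\in X$ and $a=(\xi,1)$. Then $W$ is torsion-free and is generated by $a$ and the two generators of $F$.

### 3.1 Finiteness and the word problem

By [BCK, Theorem B], a wreath product $\mathbb Z[X]\rtimes Q$ is of type $F_m$ if $Q$ is of type $F_m$ and, for $1\le i\le m$, acts on $X^i$ with finitely many orbits and stabilisers of type $FP_{m-i}$. So (★) shows that $W$ is of type $F_\infty$.

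A word of length $m$ in the generators has the form $f_0a^{\epsilon_1}f_1\cdots a^{\epsilon_k}f_k$ with $f_i\in F$. Its value is

$$\Big(\sum_i\epsilon_i\,f_0\cdots f_{i-1}\xi,\ \ f_0\cdots f_k\Big).$$

The maps $f_0\cdots f_i$ have $O(m)$ breakpoints, and all dyadic numbers involved have $O(m)$ bits. So the value can be computed, and compared with the identity, in polynomial time.

### 3.2 Homology

Fix $n$, and let $Y=\{(y_1<\dots<y_{2n})\}\subset D^{2n}$. The group $W$ acts on $Y$ through $F$. It therefore acts on the ring $\mathbb Z^Y$ of all functions, by $(g\phi)(y)=\phi(g^{-1}y)$. The finitely supported functions form an invariant ideal $\mathbb Z[Y]$, and summation $\Sigma:\mathbb Z[Y]\to\mathbb Z$ is invariant.

For $i<j$, define $u_{ij}:W\to\mathbb Z^Y$ by

$$u_{ij}(v,f)(y)=v(y_i,y_j).$$

The multiplication rule gives $u_{ij}(gh)=u_{ij}(g)+g\,u_{ij}(h)$, so $u_{ij}$ is a 1-cocycle. The cup product of 1-cocycles $c_1,\dots,c_m:W\to\mathbb Z^Y$ is the $m$-cocycle

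$$(c_1\cup\dots\cup c_m)(g_1,\dots,g_m)(y)=\prod_{k=1}^m c_k(g_k)\big((g_1\cdots g_{k-1})^{-1}y\big).\tag{1}$$

There are $(2n-1)!!$ perfect matchings $M=\{(i_1,j_1),\dots,(i_n,j_n)\}$ of $\{1,\dots,2n\}$. We write them with $i_k<j_k$ and $i_1<\dots<i_n$. Set

$$u_M=u_{i_1j_1}\cup\dots\cup u_{i_nj_n}.$$

For fixed $g_1,\dots,g_n$, the $k$th factor in (1) is nonzero for only finitely many pairs $(y_{i_k},y_{j_k})$. Every coordinate of $y$ occurs in some factor, so $u_M$ takes values in $\mathbb Z[Y]$. Hence

$$\alpha_M=\Sigma\circ u_M$$

is an $n$-cocycle on $W$ with trivial coefficients $\mathbb Z$.

Elements $v_1,\dots,v_n$ of $\mathbb Z[X]\le W$ commute and act trivially on $Y$. Thus

$$\langle\alpha_M,[v_1,\dots,v_n]\rangle=\sum_{y\in Y}\det\big(v_l(y_{i_k},y_{j_k})\big)_{k,l}.\tag{2}$$

This expression is multilinear in the $v_l$.

Say that $x_1,\dots,x_n\in X$ have *pattern* $M$ if their $2n$ endpoints are distinct and, when numbered increasingly, are paired according to $M$. Take $v_l=x_l$ in (2). A nonzero determinant forces $y$ to be the increasing list of these endpoints, and forces the pattern to be $M$. Therefore

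$$\langle\alpha_M,[x_1,\dots,x_n]\rangle=\begin{cases}\pm1&\text{if }x_1,\dots,x_n\text{ have pattern }M,\\0&\text{otherwise.}\end{cases}\tag{3}$$

Every pattern occurs, so the classes of the $\alpha_M$ are linearly independent over every field. This gives $\dim H_n(W;\mathbb Q)\ge(2n-1)!!$. By Proposition 3, **$W$ has no FCRS**.

### 3.3 A rational cross-section

We adapt Bodart's use of rational orders for wreath products [Bo]. Call a subset of $W$ *regular* if it is the bijective image of a regular language over a finite alphabet of group elements. Finite disjoint unions of regular subsets are regular. So are products and Kleene stars in which factorisation is unique. The group $F$ is regular by [GuS].

Let $J=[\frac12,\frac34]$. Choose elements of $F$ as follows:

- $t$ satisfies $t(\frac12)=\frac34$ and $t(y)>y$ on $(0,1)$;
- $p_0$ and $p_1$ map $J$ affinely onto its left and right halves;
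- $r$ satisfies $r(\frac12)=\frac58$.

Each dyadic point in the interior of $J$ is the midpoint of exactly one interval obtained from $J$ by repeated halving. So evaluation at $\frac12$ maps $S_0=\{1\}\cup\{p_0,p_1\}^*r$ bijectively onto $D\cap[\frac12,\frac34)$. The interval $[\frac12,\frac34)$ is a fundamental domain for $t$ on $(0,1)$. Hence the regular sets

$$S=\{t^k:k\in\mathbb Z\}S_0,\qquad S_+=\big(\{t^k:k\ge0\}S_0\big)\setminus\{1\}$$

map bijectively onto $D$ and $D\cap(\frac12,1)$ respectively.

Let $S'$ and $S_+'$ be their copies under affine rescaling of $[0,1]$ to $[\frac12,1]$, extended by the identity. Order $X$ lexicographically; this order is $F$-invariant. Evaluation at $\xi$ maps $T=SS'$ bijectively onto $X$. It maps $T_+=S_+S'\sqcup S_+'$ bijectively onto $\{x:x>\xi\}$. Both sets are regular.

Every finite increasing sequence $x_1<\dots<x_m$ in $X$ is therefore uniquely of the form $x_i=t_1\cdots t_i\xi$, with $t_1\in T$ and $t_2,\dots,t_m\in T_+$. So every element of $W\setminus F$ is uniquely a product

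$$t_1a^{k_1}t_2a^{k_2}\cdots t_ma^{k_m}f\qquad(m\ge1,\ k_i\ne0,\ f\in F).$$

With $Z=\{a^k:k\neq0\}$, this shows that $W=F\sqcup TZ(T_+Z)^*F$ is regular. Theorem 1(a) is proved. ∎

## 4. The pure braided Thompson group

We recall the description of $BF$ from [BBCS, BGM]. A *standard partition* $\pi$ of $[0,1]$ is one obtained by repeated halving. Let $P_\pi$ be the pure braid group with one strand for each interval of $\pi$. Refining $\pi$ gives an injective homomorphism that replaces strands by parallel strands. Put $P=\varinjlim P_\pi$.

Given $f\in F$, take $\pi$ so fine that $f$ is affine on its intervals and $f\pi$ is standard. Then $f$ sends a braid in $P_\pi$ to the same braid in $P_{f\pi}$. This defines an action of $F$ on $P$, and $BF=P\rtimes F$.

The group $BF$ is of type $F_\infty$ by [BFMWZ]. Its word problem is solvable: products are computed by passing to common refinements, and the word problems of $F$ and of the braid groups are solvable.

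### 4.1 A homomorphism to $W$

Let $p\in P_\pi$, and let $s,t\in[0,1]$ be non-dyadic. Define $L_p(s,t)$ to be the linking number of the strands whose intervals contain $s$ and $t$. Set it to $0$ if $s$ and $t$ lie in the same interval. This is unchanged by refinement, because parallel strands do not cross one another. It is additive in $p$.

For $(d,e)\in X$, use one-sided limits to define

$$\omega(p)(d,e)=L_p(d^+,e^+)-L_p(d^-,e^+)-L_p(d^+,e^-)+L_p(d^-,e^-).$$

This vanishes unless both $d$ and $e$ are division points of $\pi$. So $\omega:P\to\mathbb Z[X]$ is a homomorphism. It is $F$-equivariant, since $L_{f\cdot p}(fs,ft)=L_p(s,t)$. We obtain a homomorphism

$$\rho:BF\to W,\qquad(p,f)\mapsto(\omega(p),f).$$

### 4.2 Cocycles

For $1\le r\le2n$, define $\lambda_r:W\to\mathbb Z^Y$ by

$$\lambda_r(v,f)(y)=\log_2\,(f^{-1})'(y_r^+),$$

using the right derivative. This is a 1-cocycle by the chain rule. Since $\mathbb Z[Y]$ is an ideal, we can define an integral $3n$-cocycle on $BF$ by

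$$\beta_M=\rho^*\big(\Sigma\circ(u_M\cup\lambda_1\cup\dots\cup\lambda_{2n})\big).$$

### 4.3 Cycles

Choose a standard partition $\pi$ that contains pairwise disjoint closed intervals $I_1<\dots<I_{2n}$ inside $(0,1)$. Write $I_r=[z_r,z_r']$. Choose $f_r\in F$ supported in $I_r$, with $(f_r^{-1})'(z_r^+)=2$.

The $f_r$ commute with one another. They also centralise $P_\pi$. Indeed, $f_r$ carries one refinement of $\pi$ affinely onto another, where both subdivide only $I_r$ and into the same number of pieces. A braid in $P_\pi$ gives the same braid under these two refinements.

Let $N=\{(i_k,j_k)\}_{k\le n}$ be a matching. The squares $\sigma_1^2,\sigma_3^2,\dots,\sigma_{2n-1}^2$ of the Artin generators commute. Conjugate all of them by a single braid with a suitable underlying permutation. This gives commuting braids $p_1,\dots,p_n\in P_\pi$ such that $p_k$ has linking number $1$ between the strands $I_{i_k}$ and $I_{j_k}$, and all other linking numbers $0$. For $(i,j)=(i_k,j_k)$, we then have

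$$\omega(p_k)=(z_i,z_j)-(z_i',z_j)-(z_i,z_j')+(z_i',z_j').\tag{4}$$

Let $\zeta_N=[p_1,\dots,p_n,f_1,\dots,f_{2n}]$.

**Lemma 4.** *$\langle\beta_M,\zeta_N\rangle$ is $1$ if $M=N$, and $0$ otherwise.*

*Proof.* Expand using (1). Consider a nonzero term, indexed by a point $y\in Y$ and an ordering of the $3n$ elements.

The cocycles $u_{ij}$ vanish on $F$. So the first $n$ positions are occupied by the $p_k$, which act trivially on $Y$. By (4), each of the $2n$ intervals has an endpoint among the coordinates of $y$. Hence $y_r\in\{z_r,z_r'\}$ for every $r$. Again by (4), we must have $M=N$, and the $p_k$ must occur in their given order.

Every $f_s$ fixes such a point $y$. Moreover, $\lambda_r(f_s)(y)$ is $1$ if $s=r$ and $y_r=z_r$, and is $0$ otherwise. So the $f_r$ also occur in their given order, and $y=(z_1,\dots,z_{2n})$. When $M=N$, this one remaining term equals $1$. ∎

Thus $\dim H_{3n}(BF;\mathbb Q)\ge(2n-1)!!$. This exceeds $|A|s^{3n-1}$ for large $n$, whatever $|A|$ and $s$ are. Proposition 3 now proves Theorem 1(b). ∎

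## 5. A simple example

We use a ternary version of the twisted Brin–Thompson groups of Belk and Zaremsky [BZ]. Their binary groups are acyclic [PW]. The ternary group preserves a measure with values in $\mathbb F_2$, which lets us transfer the classes $\alpha_M$ to it. Since [BZ] treats the binary case, we prove the finiteness properties here.

### 5.1 The group $\Gamma$

Let $K=(\{0,1,2\}^{\mathbb N})^X$, a Cantor set. The group $F$ acts faithfully on $K$ by permuting coordinates. Let $c_{x,i}:K\to K$ prepend the digit $i$ to coordinate $x$. Such maps commute when their coordinates differ, and

$$f\,c_{x,i}=c_{fx,i}\,f.\tag{5}$$

We use the following terms.

- A *prefix map* is a finite, possibly empty, composite $c$ of maps $c_{x,i}$.
- A *brick* is the image of a prefix map. It determines that map. Bricks form a basis of clopen sets.
- A *basic map* is a map $cf$, with $c$ a prefix map and $f\in F$. This expression is unique.
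- A *chart* is an injective map $K\to K$ that agrees near each point with $b'b^{-1}$, for some basic maps $b,b'$.

Basic maps are closed under composition. If $b,d$ are basic and $d(K)\subset b(K)$, then $b^{-1}d$ is basic. It follows that charts are closed under composition, and that the bijective charts form a group. Call it $\Gamma$.

Let $|c|\in\mathbb Z[X]$ record the number of digits that $c$ prepends in each coordinate. By (5), $\delta(cf)=(|c|,f)$ is a monoid homomorphism from basic maps to $W$. If $\gamma=b'b^{-1}$ near $\kappa$, define the *derivative*

$$d\gamma(\kappa)=\delta(b')\delta(b)^{-1}\in W.$$

This equals $\delta(\gamma c)\delta(c)^{-1}$ for every sufficiently small brick $c(K)$ containing $\kappa$. So it is well defined and locally constant. It satisfies the chain rule $d(\gamma\eta)(\kappa)=d\gamma(\eta\kappa)\,d\eta(\kappa)$.

To *cut* a brick $c(K)$ along $x$ is to replace it by the three bricks $cc_{x,i}(K)$. A partition of a brick is *hierarchical* if it is obtained by finitely many cuts. A *grid* is the partition of $K$ according to the first $k$ digits in each of finitely many coordinates. Grids are hierarchical, and every finite clopen partition is refined by a grid.

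**(H)** A hierarchical partition of $K$ induces a hierarchical partition of every brick $B$.

This follows by induction on the number of cuts. If $B\cap B'$ is nonempty, it is a brick, and cutting $B'$ along $x$ either leaves it in one piece or cuts it along $x$.

### 5.2 Type $F_\infty$

The argument follows the general strategy of [Br1] and [BZ].

A *frame* of size $m$ is a set of $m$ charts whose images partition $K$, where each chart $\varphi$ is taken modulo $\varphi\sim\varphi f$ for $f\in F$. To cut $\varphi$ along $x$ is to replace it by the three charts $\varphi c_{x,i}$. By (5), the set of possible cuts does not depend on the representative of $\varphi$.

Write $u\le v$ if the frame $v$ is obtained from $u$ by cuts. This defines a poset $\mathcal P$, on which $\Gamma$ acts by postcomposition. We identify posets with their order complexes.

The frames above $u=\{\varphi_1,\dots,\varphi_m\}$ correspond bijectively to $m$-tuples of hierarchical partitions of $K$. By (H), the order corresponds to refinement, and common refinements are hierarchical. Thus **finitely many frames with a common lower bound have a least upper bound**.

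Every frame has a common upper bound with $\{\mathrm{id}\}$. To see this, first cut until all its charts are basic, and then cut until their images form a grid. Hence $\mathcal P$ is directed, and so contractible. It also follows that all sizes are odd.

Let $\mathcal P_N$ be the subposet of frames of size at most $N$.

**Lemma 5.** *$\Gamma$ has finitely many orbits of simplices in each $\mathcal P_N$, and all simplex stabilisers are of type $F_\infty$.*

*Proof.* The group $\Gamma$ is transitive on frames of a given size $m$, with stabiliser $F^m\rtimes S_m$. A chain $u_0<\dots<u_k$ in $\mathcal P_N$ is specified by $u_0$, one of finitely many schemes of at most $N$ cuts, and a label in $X$ for each cut. By (★), there are finitely many orbits.

Let $X_j\subset X$ be the finite set of coordinates that are cut inside the $j$th chart of $u_0$. An element $(f_j)\in F^m$ that fixes the chain preserves each $X_j$. Conversely, it fixes the chain if each $f_j$ fixes $X_j$ pointwise. So the stabiliser of the chain contains the product of these pointwise stabilisers with finite index. Now apply (★). ∎

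**Lemma 6.** *Let $r\ge2$, and let $v$ be a frame of size at least $3(3^r+1)$. Then $L=\{z:z<v\}$ is $(r-1)$-connected.*

*Proof.* Let $L_0=\{z\in L:|v\setminus z|\le3^r\}$. If $z\le z'\le v$, then $z\cap v\subset z'$. So $L_0$ is upward closed in $L$.

*Step 1: the pair $(L,L_0)$ is $(r-1)$-connected.* Add the elements of $L\setminus L_0$ in order of decreasing size. Adding $z$ attaches a cone on the open interval $(z,v)$.

Call $e\le v$ an *atom* if it is obtained from $z$ by one cut. The least upper bound of at most $r$ atoms has at most $3^r$ charts outside $z$. Since $|v\setminus z|>3^r$, this bound lies strictly below $v$.

The cones $[e,v)$, for $e$ an atom, cover $(z,v)$. Each nonempty intersection of these cones has a least element, and so is contractible. In the nerve of this cover, any $r$ or fewer vertices span a simplex. By the nerve theorem, $(z,v)$ is $(r-2)$-connected. This proves Step 1.

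*Step 2: $L_0$ lies in a contractible subcomplex of $L$.* Fix $x_0\in X$. Choose $3^r+1$ disjoint triples $\{\psi_{j0},\psi_{j1},\psi_{j2}\}$ of charts in $v$. Define charts $\varphi_j$ by $\varphi_jc_{x_0,i}=\psi_{ji}$. Let $U_j$ consist of those $z\in L$ that contain either $\varphi_j$ or the whole $j$th triple.

The least element of a chain in $L_0$ omits at most $3^r$ charts of $v$, so it contains some whole triple. The other elements of the chain contain that triple too. Hence $L_0$ lies in the union of the subcomplexes $U_j$.

For $z\in U_j\cup\{v\}$, let $m_j(z)$ be obtained by replacing the $j$th triple, if present, by $\varphi_j$. The map $m_j$ preserves order, and

$$z\ge m_j(z)\le m_j(v).$$

Let $I$ be a set of indices containing $j$. Then $m_j$ maps $\bigcap_{i\in I}U_i$ to itself, and this intersection contains $m_j(v)$. The displayed inequalities give a contraction of it. So every intersection of the $U_j$ is contractible, and their union is contractible too.

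By Step 1, $\pi_i(L_0)\to\pi_i(L)$ is onto for $i\le r-1$. By Step 2, it is trivial. ∎

Brown's criterion [Br1, Corollary 3.3] says the following. Suppose a group acts on a contractible complex with cell stabilisers of type $F_\infty$. Suppose the complex is filtered by cocompact invariant subcomplexes, and the connectivity of consecutive pairs tends to infinity. Then the group is of type $F_\infty$.

The complex $\mathcal P_N$ is obtained from $\mathcal P_{N-1}$ by coning off $\{z:z<v\}$ for each $v$ of size $N$. So Lemmas 5 and 6 show that **$\Gamma$ is of type $F_\infty$**.

### 5.3 The commutator subgroup

**Lemma 7.** *The commutator subgroup $\Gamma'$ is simple and has finite index in $\Gamma$.*

*Proof.* Matui [Ma, Theorem 4.16] proves that the topological full group of an effective, Hausdorff, purely infinite, minimal étale groupoid over a Cantor set has simple commutator subgroup.

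By definition, $\Gamma$ is the topological full group of the groupoid of germs of the maps $b'b^{-1}$. A groupoid of germs is effective. This one is Hausdorff, because a germ is determined by its source, range and derivative, all of which are continuous. It is purely infinite and minimal, because a prefix map carries $K$ into any given nonempty open set. So $\Gamma'$ is simple.

Since $\Gamma$ is finitely generated, it remains to show that every homomorphism $\chi:\Gamma\to\mathbb Q$ is zero. Fix $x_0\in X$. The Higman–Thompson group $V_3\le\Gamma$, acting in coordinate $x_0$, has finite abelianisation [Hi]. So $\chi(V_3)=0$.

Consider ordered tuples $\Phi$ of charts whose images partition $K$, now not taken modulo $F$. Given $\Phi$, choose a tuple $\Theta$ of the same size obtained from $(\mathrm{id})$ by cuts along $x_0$ and reordering. Put $\chi(\Phi)=\chi(\gamma)$, where $\gamma\Theta=\Phi$. Two choices of $\Theta$ differ by an element of $V_3$, so this is well defined. We have $\chi(\gamma\Phi)=\chi(\gamma)+\chi(\Phi)$. Also, $\chi(\Phi)$ is unchanged by reordering and by cuts along $x_0$.

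Fix an operation on one chart: either a cut along some $x\ne x_0$, or a twist $\varphi\mapsto\varphi f$. The operation commutes with the action of $\Gamma$. So it changes $\chi(\Phi)$ by an amount $\epsilon_m$ that depends only on the size $m$ of $\Phi$. Cutting another chart along $x_0$ shows that $\epsilon_m=\epsilon_3$ for all $m\ge3$.

Cutting along $x$ and then cutting all three pieces along $x_0$ gives the same nine charts as the opposite order. So for a cut, $\epsilon_m=3\epsilon_3$ for every $m$. Hence all $\epsilon_m$ vanish, and no cut changes $\chi$.

By (5), a twist followed by a cut equals a cut followed by three twists. So for a twist we again get $\epsilon_m=3\epsilon_3$, and all $\epsilon_m$ vanish.

Thus $\chi(\Phi)$ depends only on the underlying frame, and it is constant on the directed poset $\mathcal P$. Comparing the tuples $(\gamma)$ and $(\mathrm{id})$ gives $\chi(\gamma)=0$. ∎

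### 5.4 Homology

**Lemma 8.** *$\dim H_n(\Gamma;\mathbb F_2)\ge n!$ for $n\ge2$.*

*Proof.* If a clopen set $U\subset K$ is a disjoint union of $m$ bricks, put $\mu(U)=m\bmod2$. Each brick contains an odd number of cells of any sufficiently fine grid, so $\mu$ is well defined. It is finitely additive. It is $\Gamma$-invariant, because elements of $\Gamma$ take small bricks to bricks. We can therefore integrate locally constant $\mathbb F_2$-valued functions invariantly.

Reducing $\alpha_M$ modulo $2$, define

$$\tilde\alpha_M(\gamma_1,\dots,\gamma_n)=\int_K\alpha_M\big(d\gamma_1(\gamma_2\cdots\gamma_n\kappa),\ d\gamma_2(\gamma_3\cdots\gamma_n\kappa),\ \dots,\ d\gamma_n(\kappa)\big)\,d\mu(\kappa).$$

This is a cocycle on $\Gamma$. To see this, integrate the cocycle identity for $\alpha_M$, using the chain rule for the inner faces and the invariance of $\mu$ for the last face.

For $x\ne x'$, the baker's map $t_{x,x'}\in\Gamma$ is defined by $t_{x,x'}c_{x',i}=c_{x,i}$ for $i=0,1,2$. It changes only the coordinates $x$ and $x'$. Its derivative is the constant $x-x'\in\mathbb Z[X]$.

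Consider the $n!$ matchings that pair $\{1,\dots,n\}$ with $\{n+1,\dots,2n\}$. For such a matching $N$, choose $x_1,\dots,x_n\in X$ with pattern $N$. Choose $x_1',\dots,x_n'\in X$ spanning pairwise disjoint intervals to the right of all the $x_k$. The maps $t_k=t_{x_k,x_k'}$ commute. Since $\mu(K)=1$,

$$\langle\tilde\alpha_M,[t_1,\dots,t_n]\rangle\equiv\langle\alpha_M,[x_1-x_1',\dots,x_n-x_n']\rangle\pmod2.$$

Expand the right side by multilinearity. A term involving some $x_k'$ has a pattern containing the pair $(2n-1,2n)$. None of our $n!$ matchings contains that pair. By (3), the pairing matrix on these matchings is the identity modulo $2$. ∎

**Proof of Theorem 1(c).** By Lemma 8 and Proposition 3, $\Gamma$ has no FCRS. Having an FCRS passes from a finite-index subgroup to the whole group [GrS]. So $\Gamma'$ has none either. By Section 5.2 and Lemma 7, $\Gamma'$ is an infinite simple group of type $F_\infty$. Like every finitely presented simple group, it has solvable word problem. ∎

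## 6. Proof of Corollary 2

(i) Let $H\le G$ have finite index and retract onto a finite-index subgroup $G_1\le G_0$. Transfer, the retraction and Shapiro's lemma give

$$\dim H_n(G_0;\mathbb Q)\le\dim H_n(G_1;\mathbb Q)\le\dim H_n(H;\mathbb Q)=\dim H_n(G;\mathbb Q[G/H]).$$

The left side has no exponential upper bound. By Proposition 3, $G$ has no FCRS.

(ii) Suppose a finite complete term rewriting system $R$ presents the theory of $G_0$-sets. This means that terms modulo $R$ are identified with expressions $g\cdot x$, where $g\in G_0$ and $x$ is a variable, compatibly with variables and substitution. There are no constants, since no such expression is invariant under all substitutions.

Suppose an irreducible term contains a symbol of arity at least $2$. It then has at least two variable occurrences. Replace its variable occurrences by pairwise distinct variables. The new term is still irreducible, since the old one is an instance of it. Its value depends on only one variable. Renaming another variable gives a different irreducible term with the same value, which contradicts completeness.

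So every irreducible term is a word in unary symbols applied to a variable. Keep only the rules whose left-hand sides have this form, and replace their right-hand sides by normal forms. This gives a finite terminating string rewriting system on the unary symbols. Its irreducible words represent each element of $G_0$ exactly once. It is therefore an FCRS for $G_0$, contradicting Theorem 1. ∎
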